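# Exact Similarity Search in Logarithmic Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Data structures for high-dimensional similarity search usually give approximate answers, because the known exact methods need exponential space or close to linear query time. Under the Strong Exponential Time Hypothesis, efficient exact search is impossible once the dimension is $\omega(\log n)$. We show that it is possible in every dimension $O(\log n)$. For any $\varepsilon>0$ we obtain the following with $O(n^{1+\varepsilon})$ space and preprocessing time:

- *Exact nearest neighbor*, *exact furthest neighbor* and *exact maximum inner product* queries in $\{0,1\}^{c\log n}$ in time $n^{1-1/O(c\log c)}$, for every constant $c$. The same holds for Euclidean distance on a bounded integer grid.
- *Exact set similarity search* in time $n^{1-\Omega(1)}$, for sets of size $O(\log n)$ from an arbitrary universe.
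- *Exact nearest neighbor* queries in time $n^{1-\Omega(1)}$ in Hamming space of any dimension $d$, provided the neighbor is at distance $O(\log n)$. Here all bounds carry a factor $d^2$.

To our knowledge, polynomial savings for Hamming nearest neighbors in this whole range were previously known only for large batches of queries. Our main tool is a new data-dependent filter, defined by an exponential distribution on the cone generated by the data.

## 1 Introduction

Let $S$ be a set of $n$ points in $\{0,1\}^d$. We want to store $S$ so that, given a query $q$, we can quickly find a point of $S$ at minimum Hamming distance from $q$. This is the best match problem of Minsky and Papert [25]. There are two obvious solutions: scan all $n$ points, or tabulate all $2^d$ answers. The difficulty of finding anything in between is known as the curse of dimensionality.

Sivertsen's thesis [29] starts from this difficulty. It observes that exact furthest neighbor search is as hard as the best match problem, for which query time $n^{1-\Omega(1)}$ appears to require exponential space [29, Section 2.1.1]. It then develops approximate methods for furthest neighbors, distance sensitive membership and set similarity. In this paper we ask when approximation is really necessary.

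One half of the answer is known. Assume the randomized Strong Exponential Time Hypothesis (SETH). Then for every $\delta>0$ and every polynomial bound on the preprocessing time, there is a constant $c$ such that query time $O(n^{1-\delta})$ is impossible in dimension $c\log n$ [31, 3, 27]. This excludes polynomial savings for $d=\omega(\log n)$, but leaves every fixed $c$ open. For $d=100\log_2 n$, for example, the table has $n^{100}$ entries. We show that near-linear space suffices for every fixed $c$.

### 1.1 Our results

Our basic problem is the following.

**Definition (Exact maximum inner product search).** Preprocess a set $S\subseteq\{-W,\dots,W\}^d$ of $n$ points. Given $q\in\{-W,\dots,W\}^d$, return a point $x\in S$ that maximizes $q\cdot x$.

Our data structures use randomness only during preprocessing. With probability $1-n^{-\omega(1)}$ they answer **all** queries correctly, so queries may be chosen adaptively. Preprocessing times are expected. Space and query times are worst case.

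**Theorem 1.** *Fix $c\ge2$, an integer $W\ge1$ and $\varepsilon\in(0,1)$. For $d\le c\log n$ there is a data structure for exact maximum inner product search with space and preprocessing time $O(n^{1+\varepsilon})$ and query time $O(n^{1-\delta})$, where*
$$\delta=\Omega\!\left(\frac{\varepsilon^2}{c\log(cW/\varepsilon)}\right).$$
*The same bounds hold for exact nearest and furthest neighbor search in $(\{-W,\dots,W\}^d,\ell_2)$, and in particular in Hamming space.*

The constant in the $\Omega$ is absolute. Under SETH, Theorem 1 locates the onset of the curse of dimensionality in Hamming space: polynomial savings are possible for $d=O(\log n)$ and impossible for $d=\omega(\log n)$.

Set similarity applications typically have small sets over a very large universe of tokens. Our second result removes the dependence on the universe.

**Theorem 2.** *For every $c\ge2$ and $\varepsilon\in(0,1)$ there is a $\delta>0$ such that the following holds. Any $n$ sets of size at most $c\log n$ can be preprocessed in time and space $O(n^{1+\varepsilon})$ so that, given a set $q$ of size at most $c\log n$, a stored set of maximum similarity to $q$ is found in time $O(n^{1-\delta})$. The similarity may be any function of $|x|$, $|q|$ and $|x\cap q|$ that is nondecreasing in $|x\cap q|$.*

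This includes Jaccard, Braun-Blanquet and cosine similarity. For nearest neighbors it follows that only the distance needs to be logarithmic.

**Theorem 3.** *For every $c\ge2$ and $\varepsilon\in(0,1)$ there is a $\delta>0$ such that the following holds for all $d$. Any $n$ points in $\{0,1\}^d$ can be preprocessed in time and space $O(d^2n^{1+\varepsilon})$ so that a query takes time $O(d^2n^{1-\delta})$ and returns an exact nearest neighbor whenever there is a point within distance $c\log n$.*

These results are asymptotic. We have not optimized constants, and the $\delta$ that we prove in Theorems 2 and 3 is far smaller than the one in Theorem 1.

### 1.2 Related work

**Batches of queries.** Alman and Williams [3] answer $n$ exact Hamming nearest neighbor queries in dimension $c\log n$ in total time $n^{2-1/O(c\log^2c)}$. Alman, Chan and Williams [2] improve the saving in the exponent to $1/\tilde O(\sqrt c)$, which is larger than ours. Both algorithms rely on fast rectangular matrix multiplication and need the queries in advance.

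**Orthogonal ranges and partial match.** The closest data structure is due to Chan [8]. It has space $O(n^{1+\varepsilon})$ and query time $n^{1-1/O(c\log c)}$ for orthogonal range searching and $\ell_\infty$ nearest neighbors. This covers partial match and orthogonal vector queries, studied earlier by Charikar, Indyk and Panigrahy [9]. Andoni, Jiang and Weinstein [4] handle partial match with $O(\log n)$ wildcards in higher dimensions.

In these problems a single coordinate can disqualify a point, which is not the case for Hamming distance. Chen and Williams [10] reduce inner product problems to orthogonal vectors, but the overhead of the reduction exceeds the savings above. Theorem 1 contains orthogonal vector queries as a special case and matches Chan's dependence on $c$.

**Low dimensions and small distances.** Partition trees give query time about $n^{1-1/\lfloor d/2\rfloor}$ for halfspace emptiness [23]. For $d=\Theta(\log n)$ this is no polynomial saving. Some restriction on the coordinates is necessary, since without one the furthest pair problem is SETH-hard in every superconstant dimension [28]. The errata trees of Cole, Gottlieb and Lewenstein [13] give polynomial savings for distances up to a small constant times $\log n$. Theorem 3 allows any constant.

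**Approximate search.** Sublinear query time is well understood when there is a constant gap between acceptable and unacceptable answers. See [17, 5] for near neighbors, [29, 16] for furthest neighbors and [11, 1] for set similarity. Exact search corresponds to an approximation factor $1+1/d$, where these bounds give no polynomial saving.

**Techniques.** Exponential measures on convex cones are classical [30] and are related to the entropic barrier [7]. Our choice of measure is an approximate version of taking the minimum-volume cap through a point, which appears with Macbeath regions in approximate polytope membership [6]. Lemma 7 is the linear algebra method of Lovász [21] and of Frankl and Wilson [15]. Section 6.1 combines a density increment argument with fingerprints in the style of Kleitman and Winston [20]. As in the CPSJoin algorithm [29, Chapter 6], we use an average similarity to decide when to stop a recursion.

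## 2 Preliminaries

### 2.1 Model and notation

We use a real RAM with arithmetic, comparisons, and uniform and normal random samples, as in [29]. The remark in Section 5.3 shows that the finished data structure needs only $O(\log n)$-bit numbers. Logarithms are natural, and $H$ denotes Hamming distance. The parameters $c$, $W$ and $\varepsilon$ are constants.

We will split the input into groups of at most $N$ points, where $N$ is a small power of $n$, and treat each group separately. Preprocessing time polynomial in $N$ is therefore enough, as long as the degree does not depend on $c$ or $W$.

Until the proof of Theorem 1, $S$ denotes one group. We assume that $N$ is sufficiently large and that
$$d+1\le D:=c\log N .$$
We append a coordinate equal to $1$ to every data point. For a query $q$ and an integer $\tau$, define the linear function
$$f(y)=\tau y_{d+1}-\sum_{i=1}^d q_iy_i .$$
The query algorithm tries every $\tau\in[-dW^2,dW^2]$, so we only need to analyze the run in which $\tau$ is the maximum inner product. In that run we call $f(x)$ the *deficit* of $x$. Deficits of data points are integers in $[0,2dW^2]$, and the task is to find a point of deficit zero.

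### 2.2 Tools

We use three standard results.

**Fact A** ([26, 19]). *Let $Y$ have a log-concave density on a vector space and let $h$ be a nonzero linear function. Then $h(Y)$ has a log-concave density and a log-concave distribution function. If $h(Y)\ge0$, then $\mathrm E[h(Y)^2]\le2\,\mathrm E[h(Y)]^2$.*

**Fact B** ([14, 18]). *Suppose a convex body in $\mathbb R^k$ is given by a membership oracle, together with a ball of radius $r$ inside it and a concentric ball of radius $R$ containing it. Then we can sample from a distribution within total variation distance $\xi$ of uniform on the body, using $\mathrm{poly}(k,\log(R/r),1/\xi)$ operations and oracle calls.*

**Fact C** ([12, 24]). *A linear program with $k$ variables and $N$ constraints can be solved with $O(k^2N)+e^{O(\sqrt{k\log k})}\log N$ expected arithmetic operations. For $k\le D$ this is $N^{1+o(1)}$.*

## 3 Overview of approach

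Locality sensitive hashing can discard points whose deficit is a constant fraction of $d$. The hard case for exact search is when almost all points are nearly optimal and only one is optimal.

At the far end of this case, algebra helps. Suppose that *every* point of a bucket has deficit at most $m$, where $m$ is a small multiple of $\log N$. Then a polynomial of degree $m$ recognizes the optimal points. It follows that a small subset of the bucket, chosen before the query is known, contains an optimal point whenever the bucket does.

A single point of large deficit can break this argument. We therefore need buckets that come with a certificate that all their deficits are small.

We obtain such buckets from the cone $K$ generated by the points. A bucket has a random label $Y\in K$ and contains only points $x$ with $Y-x\in K$. Since $f$ is nonnegative on $K$, the number $f(Y)$ bounds every deficit in the bucket. We draw $Y$ from an exponential distribution on $K$, which gives two further properties:

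1. The distribution is memoryless. Conditioning on $x$ being in the bucket shifts $f(Y)$ by exactly $f(x)$. A query that prefers labels with small $f(Y)$ thus loses nothing on an optimal point and penalizes all others.
2. The distribution can be fitted to the data so that, for every query, $f(Y)$ is typically at most a constant times the *average* deficit. The penalty then depends on the ratio between $f(x)$ and this average, however small the average is.

In each round of filtering, either most points disappear or the average deficit drops by a constant factor. After $O(\log(cW))$ rounds, the surviving points are few enough to scan or are covered by the algebraic argument.

## 4 Cone filters

Let $B\subseteq S$ be nonempty. Write $\bar x$ for its mean, $V$ for its linear span and $K$ for the cone of nonnegative combinations of its points.

A *gauge* is a linear function $\psi$ on $V$ that is positive on $B$ and satisfies $\psi(\bar x)=1$. Let $Y_\psi$ be the random point of $K$ with density proportional to $e^{-\psi(y)}$, with respect to Lebesgue measure on $V$. We call the gauge *balanced* if
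$$\mathrm E[h(Y_\psi)]\le4D\,h(\bar x)\quad\text{for every linear $h$ that is nonnegative on $B$.}\tag{1}$$
Section 5.3 shows that a balanced gauge exists and can be found efficiently. For now we fix one.

### 4.1 Buckets

The *core* of $B$ is $B^+=\{x\in B:\psi(x)\le2\}$. By Markov's inequality it contains at least half of $B$.

Let $A\ge5$ be an integer and put $\lambda=\frac12\log A$. A random *bucket* is formed in two steps:

1. Draw a *label* $Y$ distributed as $Y_\psi/\lambda$.
2. Include each $x\in B^+$ with $Y-x\in K$ independently with probability $e^{\lambda\psi(x)}/A$.

The probability in step 2 is at most $1$ because $\psi(x)\le2$.

**Lemma 4.** *Each $x\in B^+$ belongs to the bucket with probability $1/A$. Conditioned on this event, $Y-x$ has the unconditional distribution of $Y$.*

*Proof.* The density $g$ of $Y$ satisfies $g(x+y)=e^{-\lambda\psi(x)}g(y)$ for all $y\in K$. So for every measurable $E\subseteq K$,
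$$\Pr[x\text{ is in the bucket and }Y-x\in E]=\frac{e^{\lambda\psi(x)}}A\int_Eg(x+y)\,dy=\frac1A\Pr[Y\in E].\qquad\square$$

Put
$$\kappa=\frac{16D}{\log A},\qquad u=\kappa f(\bar x).$$
Applying (1) to $f$ gives $\mathrm E[f(Y)]\le u/2$. Hence
$$\Pr[f(Y)\le u]\ge\tfrac12 .\tag{2}$$

### 4.2 Selecting a bucket

A *batch* consists of $A$ independent buckets. The query *selects* the bucket of the batch whose label minimizes $f$. For $x\in B^+$, let $\pi(x)$ be $A$ times the probability that $x$ lies in the selected bucket. Equivalently, $\pi(x)$ is the expected number of selected buckets containing $x$ when we use $A$ batches.

**Lemma 5.** *Suppose $f(\bar x)>0$ and let $x\in B^+$. If $f(x)=0$ then $\pi(x)=1$. In general,*
$$\pi(x)\le(4/A)^{\min\{1,\,f(x)/u\}} .$$

*Proof.* Put $z=f(x)$. Let $Z_1,\dots,Z_A$ be independent copies of $f(Y)$, with distribution function $F$. By Fact A, $F$ is continuous and log-concave.

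By Lemma 4, the probability that bucket $i$ contains $x$ and is selected is
$$\frac1A\Pr\Big[Z_i+z<\min_{j\ne i}Z_j\Big].$$
The events inside the brackets are disjoint for different $i$. Writing $Z_{(1)}$ and $Z_{(2)}$ for the two smallest values, we get
$$\pi(x)=\Pr[Z_{(2)}-Z_{(1)}>z].$$
This equals $1$ for $z=0$. It is nonincreasing in $z$, so it remains to treat $0<z\le u$.

Given $Z_{(2)}=y$, the probability that $Z_{(1)}<y-z$ is $F(y-z)/F(y)$. We claim that
$$\frac{F(y-z)}{F(y)}\le(2F(y))^{z/u}.\tag{3}$$
This is clear if $F(y)\ge\frac12$ or $F(y-z)=0$. Otherwise $0<y<u$ by (2), and concavity of $\log F$ gives
$$\frac{\log F(y)-\log F(y-z)}z\ \ge\ \frac{\log F(u)-\log F(y)}{u-y}\ \ge\ \frac1u\log\frac1{2F(y)},$$
which is (3).

Finally, $F(Z_{(2)})$ is the second smallest of $A$ independent uniform variables in $[0,1]$, so its mean is $2/(A+1)$. Since $z/u\le1$, Jensen's inequality and (3) give $\pi(x)\le(4/(A+1))^{z/u}$. $\square$

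We measure progress by a high moment of the deficits. Define
$$\sigma=\frac{\log(A/4)}{\kappa},\qquad\Phi(B)=\sum_{x\in B}f(x)^\sigma .$$
Our parameters will satisfy $\kappa\ge1$ and $\sigma\ge1$. By convexity,
$$|B|\,f(\bar x)^\sigma\le\Phi(B).\tag{4}$$

**Lemma 6.** *Suppose $f(\bar x)>0$. With $A$ batches, the expected sum of $\Phi$ over the selected buckets is at most $2e^{-\sigma}\Phi(B)$.*

*Proof.* Let $\mu=f(\bar x)$. Since $4/A=e^{-\kappa\sigma}\le e^{-\sigma}$, Lemma 5 gives
$$\pi(x)\le e^{-\sigma f(x)/\mu}+e^{-\sigma}.$$
The function $z\mapsto z^\sigma e^{-\sigma z/\mu}$ is maximized at $z=\mu$. Therefore
$$\sum_{x\in B^+}\pi(x)f(x)^\sigma\le e^{-\sigma}\big(|B|\mu^\sigma+\Phi(B)\big),$$
and the claim follows from (4). $\square$

### 4.3 Representatives

**Lemma 7.** *Let $m\ge1$ be an integer. Every $B'\subseteq S$ has a subset $R$ of at most $\binom{d+m}m$ points with the following property. If a linear function takes only values in $\{0,1,\dots,m\}$ on $B'$ and vanishes at some point of $B'$, then it vanishes at some point of $R$.*

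*Proof.* Map each point to the vector of all monomials of degree at most $m$ in its first $d$ coordinates. Use Gaussian elimination to choose $R$ so that its vectors form a basis for the span of the vectors of $B'$. Any polynomial of degree at most $m$ that vanishes on $R$ then vanishes on $B'$.

Let $h$ be a function as in the statement. The polynomial $\prod_{j=1}^m(h(x)-j)$ is nonzero at a point of $B'$ exactly when $h$ vanishes there. It is nonzero somewhere on $B'$, and hence somewhere on $R$. $\square$

We call the points of $R$ the *representatives* of $B'$.

## 5 The data structure

### 5.1 Description

We set
$$T=\lceil68\log(cW)\rceil,\qquad A=\big\lceil N^{1/(4T+8)}\big\rceil,\qquad m=\Big\lfloor\frac{\log N}{64c}\Big\rfloor .$$
Then $48\le T\le70\log(cW)$, and for large $N$,
$$1\le\kappa\le64c(T+2),\qquad\sigma\ge\frac{(1-o(1))\log N}{256c(T+2)^2}\ge1.\tag{5}$$
The number of representatives of a set is at most
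$$\big(e(1+D/m)\big)^m\le\big(e(1+64c^2)\big)^{\log N/(64c)}\le N^{1/4}.$$

**Preprocessing.** We build a tree. Each node has a nonempty set $B\subseteq S$ and a *level* in $\{0,\dots,T\}$. The root has the set $S$ and level $0$. At each node we do the following:

1. Find a balanced gauge for $B$. Store $\bar x$ and the core $B^+$.
2. Draw $A$ independent batches. Store all their labels, and the representatives of the first bucket of each batch.
3. If the level is below $T$, create a *child* on the next level for each nonempty bucket.
4. If $B\setminus B^+$ is nonempty, create a *successor* on the same level for this set.

A chain of successors has at most $\Lambda=1+\log_2N$ nodes, because the set size at least halves in each step. The total number of buckets in the tree is therefore at most $2(A^2\Lambda)^{T+1}\le N^{1/2}$.

**Querying.** We run Algorithm 1 from the root. To *inspect* a point is to compute its inner product with $q$ and keep it if it is the best so far.

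> **Algorithm 1:** Search$(v,f)$, where node $v$ has mean $\bar x$ and core $B^+$.
>
> 1. **If** $\kappa f(\bar x)\le m$, inspect the representatives of the first bucket of each batch.
> 2. **Else if** $v$ has level $T$, inspect all points of $B^+$.
> 3. **Else**, for each batch, select the bucket whose label minimizes $f$, and call Search on its child if the bucket is nonempty.
> 4. In all three cases, call Search on the successor of $v$ if there is one.

### 5.2 Analysis

In this subsection we assume that every gauge is balanced and that all samples are exact.

**Lemma 8 (Correctness).** *With probability at least $3^{-(T+1)}$, the search inspects a point of deficit zero.*

*Proof.* We prove the following by downward induction on $\ell$. If Search is called on a node of level $\ell$ whose set contains a point $x^*$ of deficit zero, then it succeeds with probability at least $3^{-(T-\ell+1)}$.

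The search visits the whole chain of successors, and one node of this chain has $x^*$ in its core. Consider the case that applies at this node.

*Line 1.* Here $u\le m$. By Lemma 4 and (2), the first bucket of a batch contains $x^*$ and has $f(Y)\le m$ with probability at least $1/(2A)$. So this happens in some batch with probability at least $1-e^{-1/2}>1/3$. Every point $x$ of such a bucket satisfies $Y-x\in K$, and hence
$$0\le f(x)\le f(Y)\le m.$$
Deficits are integers, so by Lemma 7 one of the representatives has deficit zero.

*Line 2.* The point $x^*$ is inspected.

*Line 3.* By Lemma 5, each selected bucket contains $x^*$ with probability $1/A$. At least one does with probability at least $1-1/e>1/3$. The children are built with fresh randomness, so the induction hypothesis applies. $\square$

**Lemma 9 (Running time).** *The expected time of the search is at most $N^{1-1/(600cT)+o(1)}$.*

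*Proof.* The tree has at most $N^{1/2}$ buckets, each with at most $N^{1/4}$ representatives. All work outside line 2 thus takes time $O(N^{3/4}\log N)$. It remains to count the points inspected in line 2.

Let $\Phi_\ell$ be the sum of $\Phi(B)$ over the visited nodes of level $\ell$. Along a chain of successors the sets decrease, so
$$\Phi_0\le\Lambda N(2dW^2)^\sigma.$$
Whether a node is visited is determined before its own batches are drawn. Line 3 is only used when $f(\bar x)>0$, so Lemma 6 gives
$$\mathrm E[\Phi_{\ell+1}]\le2\Lambda e^{-\sigma}\,\mathrm E[\Phi_\ell].$$

A node that uses line 2 has level $T$ and $f(\bar x)>m/\kappa$. By (4), it contains at most $(\kappa/m)^\sigma\Phi(B)$ points. The expected number of points inspected in line 2 is therefore at most
$$(2\Lambda)^{T+1}\,N\left(\frac{2dW^2\kappa}m\right)^{\sigma}e^{-\sigma T}.\tag{6}$$
Using (5), $m\ge\log N/(128c)$ and $cW\ge2$, we have
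$$\frac{2dW^2\kappa}m\le2^{14}c^3W^2(T+2)\le(cW)^{17}e^{T/4}\le e^{T/2}.$$
So (6) is at most $N^{1+o(1)}e^{-\sigma T/2}$. By (5) and $T\ge48$, we have $\sigma T/2\ge\log N/(600cT)$. $\square$

### 5.3 Finding a balanced gauge

Let $k=\dim V\le D$. Let $\mathcal P$ be the set of linear functions $h$ on $V$ that are nonnegative on $B$ and have $h(\bar x)=1$. Such a function satisfies $0\le h(x)\le N$ on $B$, so $\mathcal P$ is a polytope. We can optimize over it by Fact C. Every nonzero linear function on $V$ that is nonnegative on $B$ is a positive multiple of a member of $\mathcal P$.

We start with the gauge $\psi_0(y)=y_{d+1}$, put $\eta=1/(8D)$, and repeat the following steps:

1. Let $\hat y$ be the average of $N$ independent samples of $Y_\psi$.
2. Find $h\in\mathcal P$ maximizing $h(\hat y)$.
3. If $h(\hat y)\le3D$, return $\psi$. Otherwise replace $\psi$ by the gauge $(\psi+\eta h)/(1+\eta)$.

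We allow at most $16D\log N$ replacements, and return the current gauge if more would be needed.

**Lemma 10.** *Given exact samples, the procedure returns a balanced gauge with probability $1-N^{-1+o(1)}$. Every gauge it considers satisfies $N^{-2}\psi_0\le\psi\le N\psi_0$ on $K$.*

*Proof.* The upper bound on $\psi$ holds because every gauge lies in $\mathcal P$. The lower bound holds because $(1+\eta)^{-16D\log N}\ge N^{-2}$.

*Accuracy of the estimate.* Let $\Sigma$ be the covariance of $Y_\psi$ on $V$, and let $v=\hat y-\mathrm E[Y_\psi]$. Then $\mathrm E[v^\top\Sigma^{-1}v]=k/N$. So $v^\top\Sigma^{-1}v\le1/16$, except with probability $16D/N$. In that case the Cauchy–Schwarz inequality and Fact A give, for all $h\in\mathcal P$ at once,
$$\big|h(\hat y)-\mathrm E[h(Y_\psi)]\big|\le\tfrac14\sqrt{\mathrm{Var}[h(Y_\psi)]}\le\tfrac14\,\mathrm E[h(Y_\psi)].$$
With probability $1-N^{-1+o(1)}$ this holds in every round, and we assume that it does. If the test in step 3 succeeds, then (1) holds. If it fails, the chosen $h$ has $\mu:=\mathrm E[h(Y_\psi)]\ge2D$.

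*Progress.* Let $M(\psi)=\int_Ke^{-\psi(y)}dy$, and let $\psi'$ be the gauge after a replacement. By a change of variables,
$$M(\psi')=(1+\eta)^k\,M(\psi)\,\mathrm E\big[e^{-\eta h(Y_\psi)}\big].$$
Put $X=h(Y_\psi)/(4\mu)$. Then $0\le X\le\eta h(Y_\psi)$ and $\mathrm E[X]=1/4$, and Fact A gives $\mathrm E[X^2]\le1/8$. Since $e^{-X}\le1-X+X^2/2$,
$$\frac{M(\psi')}{M(\psi)}\le e^{1/8}\cdot\frac{13}{16}<e^{-1/16}.$$
Every gauge is at most $N\psi_0$ on $K$, so it has $M(\psi)\ge N^{-D}M(\psi_0)$. Hence the test succeeds within the allowed number of replacements. $\square$

**Sampling.** A point $y\in V$ lies in $K$ if and only if $\min_{h\in\mathcal P}h(y)\ge0$. Thus Fact C gives a membership test for $K$, and for the convex body
$$C_\psi=\{y\in K:\psi(y)\le1\}.$$

Let $U$ be uniform in $C_\psi$. Let $\Gamma$ be half the sum of the squares of $2k+2$ independent standard normal variables, so that $\Gamma$ has density proportional to $\gamma^ke^{-\gamma}$. The density of $\Gamma U$ at $y\in K$ is proportional to
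$$\int_{\psi(y)}^\infty\gamma^{-k}\gamma^ke^{-\gamma}\,d\gamma=e^{-\psi(y)}.$$
So $\Gamma U$ is distributed as $Y_\psi$.

To apply Fact B, take $k$ linearly independent points of $B$ as a basis of $V$. In these coordinates $C_{\psi_0}$ contains the standard simplex. By Cramer's rule it lies in a ball of radius $(DW)^{O(D)}$. Lemma 10 gives $N^{-1}C_{\psi_0}\subseteq C_\psi\subseteq N^2C_{\psi_0}$, so $\log(R/r)$ is polylogarithmic in $N$.

A tree uses at most $N^{3/2+o(1)}$ samples and biased coin flips. We generate each with error at most $N^{-2}$ in total variation. The expected time to build the tree, including its buckets and representatives, is then bounded by a polynomial in $N$ whose degree is an absolute constant.

There are at most $N^{1/2}$ nodes. By Lemma 10 and a union bound, the computed tree can be coupled to agree, with probability $1-o(1)$, with a tree that has exact samples and only balanced gauges. In the latter tree, any unbalanced gauge is replaced by a balanced one before the batches are drawn. A balanced gauge exists by Lemma 10.

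**Remark (Precision).** Once the buckets are formed, the labels can be rounded to multiples of $N^{-2}$. Indeed, at a node that uses line 3 we have $f(\bar x)\ge1$. Also $\Pr[Y-\bar x/\lambda\in K]=1/e$, so $\mathrm E[f(Y)]\ge1/(e\lambda)$. The representation $Y=\Gamma U/\lambda$ shows that the standard deviation of $f(Y)$ is at least $\mathrm E[f(Y)]/\sqrt{k+1}$. A log-concave density on the line is at most the reciprocal of its standard deviation [22], so the density of $f(Y)$ is at most polylogarithmic in $N$. Thus, for a fixed query, rounding changes no selection with probability $1-o(1)$. The labels have magnitude $N^{O(1)}$ with probability $1-o(1)$, so $O(\log N)$ bits per coordinate suffice.

### 5.4 Proof of Theorem 1

**Proposition 11.** *There are absolute constants $a\in(0,1)$ and $b\ge1$ such that the following holds for fixed $c\ge2$ and $W\ge1$ and all large $N$. Exact maximum inner product search on at most $N$ points with $d+1\le c\log N$ can be solved with space and preprocessing time $N^b$ and query time*
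$$N^{1-a/(c\log(cW))}.$$
*All queries are answered correctly with probability $1-N^{-\omega(1)}$.*

*Proof.* Build $\lceil\log^2N\rceil$ independent trees. Given $q$, run Algorithm 1 on each tree for each integer $\tau\in[-dW^2,dW^2]$. Stop every run after $N^{1-1/(700cT)}$ steps, and return the best point inspected. The total time is at most $N^{1-1/(800cT)}$, which has the stated form.

Runs with a wrong value of $\tau$ do no harm, since they only inspect points of $S$. For the right value, Lemma 9 and Markov's inequality show that a run is stopped early with probability $o(1)$. By Lemma 8 and the coupling above, each tree yields an optimal point with probability at least $3^{-(T+1)}-o(1)$.

A fixed query therefore fails with probability $e^{-\Omega(\log^2N)}$. We finish with a union bound over the $(2W+1)^d=N^{O(1)}$ queries. $\square$

*Proof of Theorem 1.* Split the input into $\lceil n/N\rceil$ groups of at most $N=\lceil n^{\varepsilon/b}\rceil$ points. Then $d+1\le c'\log N$ for some $c'=O(c/\varepsilon)$. Apply Proposition 11 to each group, and answer a query by asking every group. The space and preprocessing time are $O(n^{1+\varepsilon})$. The query time is $O(nN^{-a/(c'\log(c'W))})$, which gives the stated $\delta$.

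For Euclidean distance, map $x$ to $(x_1,\dots,x_d,x_1^2,\dots,x_d^2)$ and $q$ to $(2q_1,\dots,2q_d,-1,\dots,-1)$. The inner product of the images is $\|q\|^2-\|x-q\|^2$, so maximizing it finds a nearest neighbor. Negating the image of $q$ finds a furthest neighbor. The new dimension is $2d$ and the new coordinates are bounded by $2W^2$. On $\{0,1\}^d$, squared Euclidean distance equals Hamming distance. $\square$

## 6 Small sets and small distances

### 6.1 Set similarity search

We now consider at most $N$ sets, each with at most $t=\lfloor c\log N\rfloor$ tokens. The query $q$ also has at most $t$ tokens, and we want a stored set $x$ that maximizes $|x\cap q|$.

The plan is to guess a few rare tokens of the best intersection. Its remaining tokens will then lie in a universe of size $O(\log N)$, where Proposition 11 applies. The difficulty is to make this universe so small that the saving exceeds the cost of guessing.

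**Parameters.** Let $\beta=a/(28c^2)$, with $a$ from Proposition 11. For a constant $C_0$ define
$$C_{j+1}=C_j\log^2C_j,\qquad\eta_j=\frac\beta{\log C_j},\qquad s_j=\Big\lceil\frac{8t}{C_j}\Big\rceil .$$
We choose $C_0$ so large that, for all $j$,
$$\eta_jC_j\ge1,\qquad\eta_{j+1}C_{j+1}\ge2C_j,\qquad8c\sum_{i\ge0}\frac{\log C_i}{C_i}\le\frac1{10}.\tag{7}$$
Since $\log C_j=O(j\log j)$, the series $\sum_j\eta_j$ diverges. Let $J$ be the largest index with $\sum_{i<J}\eta_i\le1$. It depends only on $c$.

Fix $j\le J$ and drop it from the notation. For a nonempty family $B$ and a set $I$ of tokens, let
$$B[I]=\{x\in B:I\subseteq x\},\qquad w(I)=|B|\,C^{-|I|}.$$
We call $I$ *rare* if $|B[I]|\le w(I)$. In particular the empty set is rare. For a rare $I$, let
$$U(I)=\{i\notin I:I\cup\{i\}\text{ is not rare}\}.$$
Each token of $U(I)$ occurs in more than $w(I)/C$ members of $B[I]$. These members have at most $t\,w(I)$ tokens in total, so $|U(I)|\le Ct$.

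We call $B$ *$j$-regular* if the stronger bound $|U(I)|\le3\eta Ct$ holds for every rare $I$ with $|I|<s$.

By (7), the number of subsets of size at most $s$ of a set of size at most $t$ is at most
$$(et/s)^s\le C^s=O(N^{1/10}).\tag{8}$$
Only subsets $I$ of members of $B$ can have $U(I)\neq\emptyset$. So regularity can be tested in polynomial time, with an absolute degree.

**Lemma 12.** *Every nonempty family $B$ has a subfamily of size at least $|B|N^{-1/8}$ that is $j$-regular for some $j\le J$. It can be found in polynomial time.*

*Proof.* We construct nonempty families $B_j$ and token sets $G_j$ such that
$$|G_j|\le\eta_jC_jt,\qquad|x\cap G_j|\ge t\sum_{i<j}\eta_i\quad\text{for all }x\in B_j .$$
Start with $B_0=B$ and $G_0=\emptyset$. If $B_j$ is $j$-regular, stop.

Otherwise let $I$ be a violating rare set, and let $G=U(I)\setminus G_j$. Then $|G|>2\eta_jC_jt$. So there are more than $2\eta_jt\,w(I)$ incidences between tokens of $G$ and members of $B_j[I]$. Members with fewer than $\eta_jt$ tokens in $G$ account for at most $\eta_jt\,w(I)$ of these. Hence more than $\eta_jw(I)$ members have at least $\eta_jt$ tokens in $G$.

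Let $B_{j+1}$ consist of those members, and let $G_{j+1}=G_j\cup G$. By (7), $|G_{j+1}|\le2C_jt\le\eta_{j+1}C_{j+1}t$, so both invariants are preserved.

Sets have at most $t$ tokens, so the process stops at some $j\le J$. Each step retains at least a fraction $\eta_jC_j^{-8t/C_j}$ of the family. By (7), the product of these fractions is $\Omega(N^{-1/10})$, which exceeds $N^{-1/8}$ for large $N$. $\square$

**Proposition 13.** *For every $c\ge2$ there is a $\delta_0>0$ such that a set maximizing $|x\cap q|$ can be found in time $O(N^{1-\delta_0})$. Space and preprocessing time are polynomial in $N$, with an absolute degree. All queries are answered correctly with probability $1-N^{-\omega(1)}$.*

*Proof.* Use Lemma 12 to remove regular families until at most $N^{3/4}$ sets remain. A query scans the remaining sets. Each removed family has size at least $N^{5/8}$, and we treat each one separately.

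*Preprocessing.* Let $B$ be a $j$-regular family. Store $B[I]$ in a dictionary for every rare $I$ with $|I|\le s$ and $B[I]\ne\emptyset$.

If $|I|<s$, also apply Proposition 11 to the indicator vectors of the sets $x\cap U(I)$ for $x\in B[I]$, with size parameter $\lfloor w(I)\rfloor$. By (7), this parameter is at least $N^{1/2}$. Regularity gives
$$|U(I)|+1\le c'\log\lfloor w(I)\rfloor,\qquad\text{where }c'=7c\eta C\in[2,C].$$
By (8) we build only polynomially many such structures, so all are correct with probability $1-N^{-\omega(1)}$.

*Querying.* Enumerate the subsets $I\subseteq q$ of size at most $s$, and keep those in the dictionary. If $|I|=s$, scan $B[I]$. Otherwise query the structure for $I$ with $q\cap U(I)$. Among all candidates, return one with the largest intersection with $q$.

*Correctness.* Let $x^*$ be optimal in $B$. Among the rare subsets of $x^*\cap q$ of size at most $s$, let $I$ be a largest one. If $|I|=s$, then $x^*$ is scanned. Otherwise $(x^*\cap q)\setminus I\subseteq U(I)$. The set $x$ returned for $I$ then satisfies
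$$|x\cap q|\ge|I|+|x\cap q\cap U(I)|\ge|I|+|x^*\cap q\cap U(I)|=|x^*\cap q| .$$

*Running time.* The number of scanned sets is at most
$$\binom ts|B|C^{-s}\le(e/8)^s|B|\le e^{-t/C}|B| .$$
We have $c'\log c'\le7c\eta C\log C=7c\beta C$. So the call for $I$ takes time at most
$$w(I)\exp\Big(-\frac{a\log N}{14c\beta C}\Big)\le w(I)\,e^{-2t/C},$$
by the choice of $\beta$. Moreover,
$$\sum_{I\subseteq q}w(I)\le|B|(1+1/C)^t\le|B|e^{t/C}.$$
All calls together thus take time at most $|B|e^{-t/C}$. By (8), the enumeration is cheaper than this bound.

Summing over the families, the query time is $N^{3/4}+Ne^{-t/C_J}$ up to polylogarithmic factors. This is $O(N^{1-\delta_0})$ for some $\delta_0>0$. $\square$

*Proof of Theorem 2.* Split the input by set size. Split each size class into groups of at most $N=\lceil n^{\varepsilon/b'}\rceil$ sets, where $b'$ is a sufficiently large absolute constant. Apply Proposition 13 to each group, with $cb'/\varepsilon$ in place of $c$. Within a group, a set of maximum intersection has maximum similarity. We return the best answer over all groups. $\square$

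The same structure reports all sets above a similarity threshold, by scanning exactly the groups whose best set passes the threshold. This adds time $O(n^\varepsilon)$ per reported set.

### 6.2 Nearest neighbors at logarithmic distance

*Proof of Theorem 3.* As before, we split the input into groups of at most $N=n^{\Theta(\varepsilon)}$ points. Let $r=\lceil c\log n\rceil=O(\log N)$ and consider one group.

*Clusters.* As long as some remaining point $z$ has at least $\sqrt N$ remaining points within distance $4r$, remove these points as a cluster. Represent each point $x$ of the cluster by the set $x'$ of coordinates where it differs from $z$.

A query with $H(q,z)>5r$ has no point of the cluster within distance $r$, and skips it. Otherwise the corresponding set $q'$ has size at most $5r$, and
$$H(x,q)=|x'|+|q'|-2|x'\cap q'|.$$
We apply Proposition 13 for each value of $|x'|$, using the size of the cluster as the size parameter. This is at least $\sqrt N$, so $5r$ is logarithmic in it. The total query time over all clusters is $O(d\sqrt N)+N^{1-\Omega(1)}$.

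*Remaining points.* By the triangle inequality, every ball of radius $2r$ contains fewer than $\sqrt N$ remaining points. For these we use bit sampling [17]. A table chooses each coordinate independently with probability $1-N^{-1/(4r)}$, and groups the points by their values on the chosen coordinates.

A point at distance $j$ from $q$ collides with $q$ with probability $N^{-j/(4r)}$. So a table has at most $2\sqrt N$ expected collisions, and a given point within distance $r$ collides with probability at least $N^{-1/4}$.

Use $\lceil N^{1/4}\rceil$ tables and stop after inspecting $16N^{3/4}$ points. A given point within distance $r$ is found with probability at least $1-1/e-1/4>1/3$. With $O(d+\log^2N)$ independent repetitions, all $2^d$ queries succeed with probability $1-N^{-\omega(1)}$. This part takes query time $d^2N^{3/4+o(1)}$.

We return the closest candidate over all groups. Summing the costs gives the theorem. $\square$

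## 7 Conclusion

We have shown that exact nearest neighbor, furthest neighbor and inner product search admit near-linear space and polynomially sublinear query time in every dimension $O(\log n)$, for bounded integer coordinates. Under SETH this range of dimensions cannot be extended. For set similarity and Hamming nearest neighbors, it is enough that the set size or the distance is logarithmic.

We do not know the best dependence on $c$. Any asymptotic improvement of this dependence in Theorem 1 would also improve on the bound of [8] for orthogonal vector queries.

**Open problem 1.** With space $O(n^{1+\varepsilon})$, can exact Hamming nearest neighbor queries be answered in time $n^{1-1/\tilde O(\sqrt c)}$, matching the batch bound of [2]?

The saving in Section 6 is tiny because the series $\sum_j\eta_j$ diverges very slowly.

**Open problem 2.** Do Theorems 2 and 3 hold with $\delta=1/\mathrm{poly}(c/\varepsilon)$?

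Finally, cone filters need the deficit to be nonnegative, so they only find extreme points.

**Open problem 3.** Can *exact annulus* queries, which ask for a point at a prescribed distance from $q$, be answered in time $n^{1-\Omega(1)}$ with near-linear space when $d=O(\log n)$?

## References

1. T. D. Ahle and J. B. T. Knudsen. Subsets and supermajorities: Optimal hashing-based set similarity search. FOCS 2020.
2. J. Alman, T. M. Chan and R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
3. J. Alman and R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.
4. A. Andoni, S. Jiang and O. Weinstein. A framework for building data structures from communication protocols. STOC 2025.
5. A. Andoni, T. Laarhoven, I. Razenshteyn and E. Waingarten. Optimal hashing-based time-space trade-offs for approximate near neighbors. SODA 2017.
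6. S. Arya, G. D. da Fonseca and D. M. Mount. Optimal approximate polytope membership. SODA 2017.
7. S. Bubeck and R. Eldan. The entropic barrier: A simple and optimal universal self-concordant barrier. COLT 2015.
8. T. M. Chan. Orthogonal range searching in moderate dimensions: k-d trees and range trees strike back. SoCG 2017.
9. M. Charikar, P. Indyk and R. Panigrahy. New algorithms for subset query, partial match, orthogonal range searching, and related problems. ICALP 2002.
10. L. Chen and R. Williams. An equivalence class for orthogonal vectors. SODA 2019.
11. T. Christiani and R. Pagh. Set similarity search beyond MinHash. STOC 2017.
12. K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM* 42, 1995.
13. R. Cole, L.-A. Gottlieb and M. Lewenstein. Dictionary matching and indexing with errors and don't cares. STOC 2004.
14. M. Dyer, A. Frieze and R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM* 38, 1991.
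15. P. Frankl and R. M. Wilson. Intersection theorems with geometric consequences. *Combinatorica* 1, 1981.
16. M. Hajiaghayi and M. Monemizadeh. Finding the farthest in high dimensions: Dynamic diameter and farthest-neighbor search. arXiv:2611.17050, 2026.
17. P. Indyk and R. Motwani. Approximate nearest neighbors: Towards removing the curse of dimensionality. STOC 1998.
18. R. Kannan, L. Lovász and M. Simonovits. Random walks and an $O^*(n^5)$ volume algorithm for convex bodies. *Random Structures & Algorithms* 11, 1997.
19. S. Karlin, F. Proschan and R. E. Barlow. Moment inequalities of Pólya frequency functions. *Pacific J. Math.* 11, 1961.
20. D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. *Discrete Math.* 41, 1982.
21. L. Lovász. Flats in matroids and geometric graphs. In *Combinatorial Surveys*, 1977.
22. L. Lovász and S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Structures & Algorithms* 30, 2007.
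23. J. Matoušek. Reporting points in halfspaces. *Computational Geometry* 2, 1992.
24. J. Matoušek, M. Sharir and E. Welzl. A subexponential bound for linear programming. *Algorithmica* 16, 1996.
25. M. Minsky and S. Papert. *Perceptrons*. MIT Press, 1969.
26. A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34, 1973.
27. A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
28. B. Saha, Y. Xu and C. Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887, 2026.
29. J. Sivertsen. *Similarity Problems in High Dimensions*. PhD thesis, IT University of Copenhagen, 2017. arXiv:1906.04842.
30. E. B. Vinberg. The theory of convex homogeneous cones. *Trans. Moscow Math. Soc.* 12, 1963.
31. R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. *Theoretical Computer Science* 348, 2005.
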